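# Makespan scheduling on identical machines in time $2^{O(1/\varepsilon)}+O(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $(1+\varepsilon)$-approximation algorithm for $P||C_{\max}$ with running time $2^{O(1/\varepsilon)}+O(n)$. Jansen, Klein and Verschae obtained the exponent $O(\varepsilon^{-1}\log^4\varepsilon^{-1})$ in 2016. The best previous exponent, due to Jansen (December 2026), is $O(\varepsilon^{-1}\log\varepsilon^{-1})$. We remove the last logarithmic factor. The same dependence on $\varepsilon$ holds for machine covering, for the convex and concave objectives treated by Jansen, Klein and Verschae, and for uniform machines with bounded speed ratio.

## 1. Introduction

In $P||C_{\max}$ we assign $n$ jobs with sizes $p_j>0$ to $m$ identical machines. The *load* $\ell_i$ of machine $i$ is the total size of its jobs. The goal is to minimize the *makespan* $\max_i\ell_i$.

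### Previous results

The following running times are known for a $(1+\varepsilon)$-approximation.

| Authors | Running time |
|---|---|
| Hochbaum, Shmoys [9] | $(n/\varepsilon)^{O(\varepsilon^{-2})}$ |
| Alon, Azar, Woeginger, Yadid [1] | doubly exponential in $1/\varepsilon$, plus $O(n)$ |
| Jansen [10] | $2^{O(\varepsilon^{-2}\log^3\varepsilon^{-1})}+\mathrm{poly}(n)$ |
| Jansen, Klein, Verschae [12] | $2^{O(\varepsilon^{-1}\log^4\varepsilon^{-1})}+O(n\log n)$ |
| Jansen, Rohwedder [13] | $2^{O(\varepsilon^{-1}\log^2\varepsilon^{-1})}+O(n)$ |
| Berndt, Deppert, Jansen, Rohwedder [2] | $2^{O(\varepsilon^{-1}\log\varepsilon^{-1}\log\log\varepsilon^{-1})}+O(n)$ |
| Jansen [11] | $2^{O(\varepsilon^{-1}\log\varepsilon^{-1})}+O(n)$ |

Chen, Jansen and Zhang [4] excluded time $2^{O((1/\varepsilon)^{1-\delta})}+\mathrm{poly}(n)$, for every $\delta>0$, under the Exponential Time Hypothesis. Refutations of that hypothesis were announced in October 2026 (see [14]). Jansen [11] shows that the lower bound needs only a weaker assumption: for no $\delta>0$ can 3-SAT formulas of size $S$ be decided in time $2^{O(S^{1-\delta})}$. He notes that this does not exclude the dependence $2^{O(1/\varepsilon)}$. Our results use no complexity assumption.

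### New results

As in [11], arithmetic operations, comparisons, floors and array accesses have unit cost. All algorithms are deterministic, and $0<\varepsilon\le 1/2$.

**Theorem 1.** *$P||C_{\max}$ has a $(1+\varepsilon)$-approximation algorithm with running time $2^{O(1/\varepsilon)}+O(n)$.*

For the second result, fix a function $f:\mathbb R_{\ge0}\to\mathbb R_{\ge0}$ that can be evaluated at unit cost. We assume the sensitivity condition of [12]: there is a constant $\gamma$ such that, for all sufficiently small $\delta>0$,
$$|x-y|\le\delta y\quad\Longrightarrow\quad |f(x)-f(y)|\le\gamma\delta f(y).\tag{1}$$

**Theorem 2.**

**(a)** *On identical machines, the following can be approximated within a factor $1\pm\varepsilon$ in time $2^{O(1/\varepsilon)}+O(n\log n)$:*

- *minimizing $\sum_i f(\ell_i)$ or $\max_i f(\ell_i)$, for convex $f$;*
- *maximizing $\sum_i f(\ell_i)$ or $\min_i f(\ell_i)$, for concave $f$.*

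*This includes machine covering, that is, maximizing $\min_i\ell_i$.*

**(b)** *On uniform machines with speeds $s_i\in[1,\rho]$, the makespan $\max_i\ell_i/s_i$ can be approximated within a factor $1+\varepsilon$ in time $2^{O(\rho/\varepsilon)}+O(n+m)$.*

For unrestricted speeds we do not improve the bound of [11]. For the particular objective $\sum_i\ell_i^q$ with fixed $q>1$, a faster scheme is known [5].

### Method and credit

Geometric rounding leaves $\Theta(\varepsilon^{-1}\log\varepsilon^{-1})$ job sizes. We therefore cannot afford even one bit of state per size.

Normalize the optimum to about $1$, and divide the jobs into $1/\varepsilon$ groups of *additive* width $\varepsilon$. Buchem, Rohwedder, Vredeveld and Wiese [3] showed that jobs may be treated as divisible, at a cost of $\varepsilon$ per machine, provided each machine receives an integral number of jobs from each group. We build on this in three steps.

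1. We average the sizes inside each group so that few sizes have multiplicities of the same order of magnitude (Section 4).
2. We require the exact number of jobs from each group, but let the number of jobs of size $p$ be exceeded by a factor $1+O(p)$. We show that there is then a solution with only $O(1/\varepsilon)$ configurations in each binary digit of its multiplicity vector (Section 5).
3. We compute a solution digit by digit. A size has to be remembered only at digits close to its own multiplicity. A state therefore has $O(1/\varepsilon)$ bits (Section 6).

These three steps are the new part, and they use several known ideas. The pigeonhole exchange in step 2 is due to Eisenbrand and Shmonin [6]. Solving integer programs by repeated halving is due to Jansen and Rohwedder [13]. Jansen [11] uses a dynamic program that enforces only some constraints in each state; he selects them by size, while we select them by multiplicity. The treatment of very small and very large jobs follows [1].

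Throughout, $\log=\log_2$.

## 2. A general statement

Let $k\ge5$ be an integer and let $\Lambda=\{0,1,\dots,2k^2\}$. Each machine $i$ has a *colour* $h(i)\in\{1,\dots,k\}$. Each colour $h$ has a cost table $\phi_h:\Lambda\to\mathbb R\cup\{+\infty\}$. For $\lambda\in\Lambda^m$, let $\Phi(\lambda)$ be either $\sum_i\phi_{h(i)}(\lambda_i)$ or $\max_i\phi_{h(i)}(\lambda_i)$. Call a schedule *short* if all its loads are at most $k^2$.

**Theorem 3.** *Suppose a short schedule exists. In time $2^{O(k)}+O(n+m)$ one can compute a schedule, with load vector $\ell$, and a vector $\lambda\in\Lambda^m$ such that:*

1. *$\|\ell-\lambda\|_\infty\le 11k$;*
2. *for every short schedule, with load vector $\ell^*$, there is $\lambda^*\in\Lambda^m$ with $\|\lambda^*-\ell^*\|_\infty\le9k$ and $\Phi(\lambda)\le\Phi(\lambda^*)$.*

We first deduce Theorems 1 and 2. Sections 3–7 prove Theorem 3.

**Proof of Theorem 1.** We may assume $m\le n$. Let $B=\max\{\max_jp_j,\ \sum_jp_j/m\}$. List scheduling [8] shows that $B\le\mathrm{OPT}\le2B$. Put $k=\lceil40/\varepsilon\rceil$ and scale the sizes so that $2B=k^2$. An optimal schedule is then short.

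Apply Theorem 3 with one colour and $\Phi(\lambda)=\max_i\lambda_i$. The resulting makespan is at most
$$\mathrm{OPT}+20k=\mathrm{OPT}+40B/k\le(1+\varepsilon)\mathrm{OPT}.\qquad\blacksquare$$

**Proof of Theorem 2(a).** Among the optimal schedules, choose one minimizing $\sum_i\ell_i^2$. Let $\ell_{\min}$ be its least load. Every job $j$ on a machine $i$ satisfies
$$\ell_i-p_j\le\ell_{\min}.\tag{2}$$
Otherwise, moving $j$ to a least loaded machine replaces two loads by two loads strictly between them, with the same sum. By convexity or concavity the objective does not get worse, and $\sum_i\ell_i^2$ decreases.

If $m>n$, then (2) shows that giving each job its own machine is optimal. So assume $m\le n$, and let $L=\sum_jp_j/m$. A job larger than $L$ is alone on its machine, since any other job there would violate (2). Remove such a job together with one machine, recompute $L$, and repeat. After sorting, this takes linear time. Since $f\ge0$, it suffices to approximate the remaining instance.

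In the remaining instance all $p_j\le L$. Choose an optimal schedule for it as above. By (2), all loads are at most $2L$. If some load is below $L$, then another load $\ell_i$ exceeds $L$. Machine $i$ then has at least two jobs, and (2) applied to its smallest job gives $\ell_{\min}\ge\ell_i/2>L/2$. Thus all loads lie in $[L/2,2L]$.

Let $k\ge72$. Scale the sizes, and the argument of $f$, so that $2L=k^2$. Condition (1) is unaffected. Use one colour, and set $\phi(t)=+\infty$ for $t<k^2/8$. For $t\ge k^2/8$, set $\phi(t)=f(t)$ when minimizing and $\phi(t)=-f(t)$ when maximizing. Take $\Phi$ to be the sum or the maximum, according to the objective.

Apply Theorem 3, and let $\ell^*$ be the optimal load vector above. Then $\lambda_i^*\ge k^2/4-9k\ge k^2/8$. Hence $\Phi(\lambda)\le\Phi(\lambda^*)<\infty$, so every $\lambda_i\ge k^2/8$. It follows that
$$|\lambda_i^*-\ell_i^*|\le(36/k)\,\ell_i^*,\qquad|\ell_i-\lambda_i|\le(88/k)\,\lambda_i.$$
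By (1) and $\Phi(\lambda)\le\Phi(\lambda^*)$, the schedule is within a factor $1\pm O(1/k)$ of optimal. Take $k=\Theta(1/\varepsilon)$. $\blacksquare$

**Proof of Theorem 2(b).** Compute $T\in[\mathrm{OPT},2\,\mathrm{OPT}]$ in time $O(n+m)$, for example by [11, Theorem 1.1] with accuracy $1/2$. Put $q=\lceil2/\varepsilon\rceil$ and $k=\lceil40\rho q\rceil$. Scale the sizes so that $\rho T=k^2$. An optimal schedule is then short.

Let $s_i'=\lfloor qs_i\rfloor/q$, so that $1\le s_i'\le s_i\le(1+1/q)s_i'$. There are at most $k$ rounded speeds, and we use them as colours. Apply Theorem 3 with $\Phi(\lambda)=\max_i\lambda_i/s_i'$. The makespan is at most $(1+1/q)\mathrm{OPT}+20k$. Finally, $20k=20\rho T/k\le\mathrm{OPT}/q$. $\blacksquare$

## 3. Two tools

The first tool is a classical bound on integer partitions.

**Lemma 4.** *For $W\ge1$, at most $e^{3\sqrt W}$ multisets of positive integers have sum at most $W$.*

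**Proof.** For every $t>0$, their number is at most $e^{tW}\prod_{g\ge1}(1-e^{-tg})^{-1}$. The natural logarithm of the product is
$$\sum_{r\ge1}\frac1{r(e^{tr}-1)}\le\frac1t\sum_{r\ge1}\frac1{r^2}\le\frac2t.$$
Take $t=W^{-1/2}$. $\blacksquare$

The second tool is the rounding theorem of Buchem et al. [3]. We state it with the hypothesis we need, and include a proof in push–relabel style [7].

Consider jobs with real sizes, partitioned into groups, such that sizes in one group differ by at most $w$. Fix integers $c_{ig}\ge0$ such that $\sum_ic_{ig}$ is the number of jobs in group $g$. A schedule is *conforming* if each machine $i$ has exactly $c_{ig}$ jobs from each group $g$.

For a set $S$ of machines, put $c_g(S)=\sum_{i\in S}c_{ig}$. Let $\mathrm{lo}(S)$ be the total size obtained by taking the $c_g(S)$ smallest jobs from every group $g$. Define $\mathrm{hi}(S)$ in the same way with the largest jobs.

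**Lemma 5.** *Suppose $\alpha_i\le\beta_i$ for all $i$, and every set $S$ of machines satisfies*
$$\mathrm{lo}(S)\le\sum_{i\in S}\beta_i,\qquad\sum_{i\in S}\alpha_i\le\mathrm{hi}(S).$$
*Then a conforming schedule with $\alpha_i-w\le\ell_i\le\beta_i+w$ for all $i$ can be found in polynomial time.*

In particular, suppose a *fractional* assignment gives machine $i$ a total of exactly $c_{ig}$ jobs from group $g$. Then the hypothesis holds with $\alpha_i=\beta_i$ equal to the fractional load of $i$.

**Proof.** Start with any conforming schedule, and give every machine height $0$. The height $H(j)$ of a job is the height of its machine. Write $j\succ j'$ if $j$ and $j'$ are in the same group and $p_j>p_{j'}$. Call machine $i$ *overloaded* if $\ell_i>\beta_i+w$.

While there is an overloaded machine $i$, do the following. If there are a job $j$ on $i$ and a job $j'\prec j$ with $H(j')=H(j)-1$, swap them. Otherwise raise the height of $i$ by one. Two invariants hold:

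- (a) every machine $i$ of positive height has $\ell_i>\beta_i$;
- (b) $j\succ j'$ implies $H(j)\le H(j')+1$.

Invariant (a) holds because only overloaded machines are raised or lose load, and a swap removes at most $w$. A raise preserves (b) because no swap was available. Now consider a swap of $j\succ j'$, whose heights beforehand are $r$ and $r-1$. Every $j''\succ j$ also satisfies $j''\succ j'$, so $H(j'')\le r$. Every $j''\prec j'$ also satisfies $j''\prec j$, so $H(j'')\ge r-1$. Thus the swap preserves (b).

To bound the heights, draw an arc $i\to i'$ whenever $j\succ j'$ for some $j$ on $i$ and $j'$ on $i'$. Let $S$ be the set of machines reachable from an overloaded machine $i$. No arc leaves $S$, so the total load of $S$ equals $\mathrm{lo}(S)\le\sum_{i'\in S}\beta_{i'}$. Hence some $i'\in S$ has $\ell_{i'}<\beta_{i'}$, and it has height $0$ by (a). By (b), the height of $i$ is at most $m-1$. A machine is still overloaded just after it is raised, so there are at most $m^2$ raises.

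Number the jobs in nondecreasing order of size. The nonnegative quantity $\sum_jjH(j)$ increases by at most $n^2$ in a raise and decreases by at least $1$ in a swap. So the procedure stops after polynomially many steps, with all $\ell_i\le\beta_i+w$.

Now reset the heights and run the procedure again from the current schedule, with negated sizes and with $-\alpha_i$ in place of $\beta_i$. This establishes the lower bounds. In this second run, a true load increases only when it is below $\alpha_i-w$, and then by at most $w$. The upper bounds are therefore preserved. $\blacksquare$

## 4. Simplifying the instance

From now on we are in the setting of Theorem 3, so all sizes are at most $k^2$. All implicit constants are absolute.

### 4.1 The integer instance $I$

Greedily combine the jobs smaller than $k$ into bundles with sizes in $[k,2k)$. Set aside the remainder, whose total size is less than $k$. Treat each bundle as one job, and round all sizes down to integers. This gives an instance $I$ with sizes in $\{k,\dots,k^2\}$.

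The *group* of a size $p$ is $\lfloor p/k\rfloor\in\{1,\dots,k\}$. Let $n_g$ be the number of jobs of $I$ in group $g$, and put
$$\tau_g=g/k,\qquad F_g=\big\lceil\sqrt{k/g}\,\big\rceil\le2\sqrt{k/g}.$$
If a machine has load at most $2k^2$ and holds $c_g$ jobs from group $g$, then
$$\sum_gc_g\le\sum_gg\,c_g\le2k.\tag{3}$$

Every short schedule, with loads $\ell_i^*$, gives a schedule of $I$ with loads
$$\ell_i'\in[\ell_i^*-4k,\ \ell_i^*+2k].\tag{4}$$
To see this, lay the bundles end to end, starting at $0$. Let $t_i$ be the total size of the jobs smaller than $k$ on machines $1,\dots,i$, with $t_0=0$. Move each $t_i$ down to the nearest bundle boundary; it moves by less than $2k$. Replace the small jobs on machine $i$ by the bundles between the moved points $t_{i-1}$ and $t_i$. All bundles are assigned, and each load changes by less than $2k$. By (3), rounding down loses at most a further $2k$.

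### 4.2 The averaged instance $\bar I$

Fix a nonempty group $g$. Write $N=n_g$ and $F=F_g$, and let $p_1\le\dots\le p_N$ be the sizes of its jobs in $I$. Define
$$d_0=0,\qquad d_{\nu+1}=d_\nu+1+\lfloor d_\nu/F\rfloor.$$
Then $d_{\nu+1}\ge(1+1/F)d_\nu$, and hence $d_{\nu+F}\ge2d_\nu$.

We mark two kinds of positions $t\in\{0,\dots,N\}$ as *cuts*.

- Position $t$ is a *rank cut* if $\min\{t,N-t\}$ is one of the $d_\nu$. In particular, $0$ and $N$ are rank cuts.
- Divide $[gk,(g+1)k)$ into $F$ half-open cells of equal length. Position $t$ is a *value cut* if $p_t$ and $p_{t+1}$ lie in different cells. There are at most $F-1$ value cuts.

Two consecutive cuts $t'<t''$ define the *block* of jobs $t'+1,\dots,t''$. Let $\bar p_j$ be the average size in the block containing $j$. The sequence $\bar p_j$ is nondecreasing, stays in group $g$, and satisfies $|\bar p_j-p_j|\le k/F$.

The instance $\bar I$ gives job $j$ the size $\lfloor\bar p_j\rfloor$. The jobs of size $a$ in $\bar I$ form *class* $a$. Let $b_a$ be their number, and let $A_g$ be the set of sizes $a$ in group $g$ with $b_a>0$. Each class is a union of consecutive blocks. Therefore
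$$\text{the average size in }I\text{ of the jobs of class }a\text{ lies in }[a,a+1).\tag{5}$$

Each group has $O(k\log(2n))$ blocks. So the numbers $b_a$ can be computed from the size multiplicities of $I$ in time polynomial in $k$ and $\log n$.

**Lemma 6.** *Let $P_g(t)=\sum_{j\le t}p_j$ and $\bar P_g(t)=\sum_{j\le t}\bar p_j$.*

**(a)** *For $0\le t\le n_g$, we have $|\bar P_g(t)-P_g(t)|\le g\min\{t,n_g-t\}$.*

**(b)** *For real numbers $0<X\le Y$, at most $2F_g\log(8F_gY/X)$ sizes $a\in A_g$ satisfy $X\le b_a\le Y$.*

**Proof.** (a) Suppose $t\le N/2$ and $d_\nu\le t<d_{\nu+1}$. Then $d_\nu$ is a cut and $t-d_\nu\le t/F$. By symmetry, every position $t$ is within distance $\min\{t,N-t\}/F$ of a cut. The two prefix sums agree at cuts, and their difference changes by at most $k/F$ per step. The claim follows from $k/F^2\le g$.

(b) Each class is an interval $(t',t'']$ between two cuts. At most $2(F-1)$ classes have a value cut as an endpoint, and at most one has $t'<N/2<t''$. Every other class has the form $(d_{\nu'},d_\nu]$ or $(N-d_\nu,N-d_{\nu'}]$ with $\nu'<\nu$. Each $\nu$ arises in this way from at most two classes.

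For such a class,
$$d_\nu\ge b_a\ge d_\nu-d_{\nu-1}\ge\frac{d_\nu}{F+1}.$$
Thus $X\le b_a\le Y$ implies $X\le d_\nu\le2FY$. Since $d_{\nu+F}\ge2d_\nu$, at most $F\log(4FY/X)$ indices $\nu$ have this property. The total is at most $2F+2F\log(4FY/X)=2F\log(8FY/X)$. $\blacksquare$

Averaging can change the loads of a fixed schedule by much more than $k$. The next lemma shows that a different schedule avoids this error.

**Lemma 7.** *For every short schedule with load vector $\ell^*$, the instance $\bar I$ has a schedule with load vector $\lambda^*\in\Lambda^m$ and $\|\lambda^*-\ell^*\|_\infty\le9k$.*

**Proof.** Take the schedule of $I$ from (4), with loads $\ell_i'$ and group counts $c_{ig}$. Put $e_i=\sum_gg\,c_{ig}$. By (3), $e_i\le2k$.

We apply Lemma 5 to the sizes $\bar p_j$, with $w=k$, $\alpha_i=\ell_i'-e_i$ and $\beta_i=\ell_i'+e_i$. Let $S$ be a set of machines, and write $c_g=c_g(S)$. Lemma 6(a) gives
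$$\mathrm{lo}(S)=\sum_g\bar P_g(c_g)\le\sum_g\big(P_g(c_g)+gc_g\big)\le\sum_{i\in S}(\ell_i'+e_i).$$
Since $\bar P_g(n_g)=P_g(n_g)$, it also gives
$$\mathrm{hi}(S)\ge\sum_g\big(P_g(n_g)-P_g(n_g-c_g)-gc_g\big)\ge\sum_{i\in S}(\ell_i'-e_i).$$

We obtain a conforming schedule whose loads, under the sizes $\bar p_j$, are within $3k$ of $\ell_i'$. Taking floors loses at most $2k$ per machine. The loads in $\bar I$ are therefore integers in $[\ell_i^*-9k,\ \ell_i^*+5k]$. They belong to $\Lambda$ because $k^2+5k\le2k^2$. $\blacksquare$

## 5. Sparse binary expansions

A *configuration* consists of a colour $h$ and a possibly empty multiset of sizes from $\bigcup_gA_g$ with sum at most $2k^2$. The elements of the multiset are its *slots*, and their sum is its *load*. Its *cost* is $\phi_h$ evaluated at its load. By Lemma 4, there are $2^{O(k)}$ configurations, and they can be listed in time $2^{O(k)}$.

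For a multiset $x$ of configurations, let $|x|$ be its cardinality and $\mathrm{cost}(x)$ its total cost. We also use three counts:

- $M_h(x)$, the number of configurations of colour $h$;
- $N_g(x)$, the number of slots in group $g$;
- $U_a(x)$, the number of slots of size $a$.

By (3),
$$\sum_gg\,N_g(x)\le2k|x|.\tag{6}$$

Let $m_h$ be the number of machines of colour $h$. For $\kappa\in\{0,1,2\}$, call $x$ a *$\kappa$-solution* if, for all $h$, $g$ and $a\in A_g$,
$$M_h(x)=m_h,\qquad N_g(x)=n_g,\qquad U_a(x)\le(1+\kappa\tau_g)\,b_a.$$
Every schedule of $\bar I$ with loads in $\Lambda$ gives a $0$-solution.

The next estimate is used both in the structure theorem and in the algorithm. Given $\sigma>0$ and $u\in\mathbb Z_{\ge0}^k$, define
$$z_g=\frac{4(u_g+1)}{\tau_g},\qquad W_g=\{a\in A_g:\ \sigma/2\le b_a\le\sigma z_g^2\}.\tag{7}$$

**Lemma 8.** *If $s\ge k$ and $\sum_ggu_g\le2ks$, then*
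$$\sum_{g=1}^k(|W_g|+1)\log z_g=O(k^{7/8}s^{1/8}).$$

**Proof.** We have $z_g\ge4$ and $z_g\ge F_g$. By Lemma 6(b),
$$|W_g|\le2F_g\log(16F_gz_g^2)\le10F_g\log z_g.$$
So the $g$-th summand is $O(\sqrt{k/g}\,\log^2z_g)$.

Put $v_g=\tau_g(u_g+1)$. Then $\sum_gv_g\le2s+k\le3s$ and $z_g=4v_g(k/g)^2$. Since $\log^2z=O(z^{1/8})$ for $z\ge1$, the $g$-th summand is $O\big((k/g)^{3/4}v_g^{1/8}\big)$. Hölder's inequality gives
$$\sum_{g=1}^k(k/g)^{3/4}v_g^{1/8}\le\Big(\sum_{g=1}^k(k/g)^{6/7}\Big)^{7/8}\Big(\sum_{g=1}^kv_g\Big)^{1/8}\le(7k)^{7/8}(3s)^{1/8}.\qquad\blacksquare$$

From now on, $\sigma$ ranges over the powers of two $1,2,4,\dots$, and $\sigma R$ denotes $\sigma$ copies of the multiset $R$.

**Theorem 9.** *There is an absolute integer constant $C\ge1$ with the following property. For every $0$-solution $x^*$ there is a $1$-solution*
$$x=\sum_{\sigma\le m}\sigma R_\sigma$$
*with $\mathrm{cost}(x)\le\mathrm{cost}(x^*)$ and $|R_\sigma|\le Ck$ for every $\sigma$.*

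**Proof.** We work in stages $\sigma=1,2,4,\dots$. During stage $\sigma$ we maintain a multiset
$$x=\sum_{\sigma'<\sigma}\sigma'R_{\sigma'}+\sigma R+2\sigma R'.$$
Initially $\sigma=1$, $R=x^*$ and $R'=\emptyset$. Copies of a configuration in $R$ count as distinct elements.

At any moment, put $u_g=N_g(R)$ and define $z_g$ and $W_g$ by (7). Call $a\in A_g$ *protected* if $b_a\le\sigma z_g^2$. The *signature* of a subset $S\subseteq R$ lists all $M_h(S)$, all $N_g(S)$, and $U_a(S)$ for the protected sizes $a$.

Suppose two distinct subsets of $R$ have the same signature. Removing their intersection gives disjoint subsets $S,S'$ with the same signature. They have equal cardinality, so both are nonempty. Name them so that $\mathrm{cost}(S)\le\mathrm{cost}(S')$.

An *exchange* removes both $S$ and $S'$ from $R$ and adds $S$ to $R'$. Its effect on $x$ is to replace $\sigma S'$ by $\sigma S$. It preserves all $M_h(x)$ and $N_g(x)$, and it does not increase the cost.

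Perform exchanges, updating $u_g$ and the protected sizes each time, until all subsets of $R$ have different signatures. Then set $R_\sigma=R$, and begin stage $2\sigma$ with $R:=R'$ and $R':=\emptyset$. Since $|x|=m$ throughout, nothing is left once $\sigma>m$.

*The multiset $x$ is always a $1$-solution.* Fix $a\in A_g$ and a stage $\sigma$. The value $U_a(x)$ changes only in exchanges in which $a$ is unprotected. Consider the first such exchange of this stage, if there is one, and let $u=N_g(R)$ just before it. Then $b_a>\sigma\,(4(u+1)/\tau_g)^2$, so
$$\sigma<b_a,\qquad\sigma u\le\frac{\tau_g}4\sqrt{\sigma b_a}.$$
The sets $S$ used from this moment to the end of the stage are disjoint subsets of the present $R$. Each exchange increases $U_a(x)$ by at most $\sigma N_g(S)$. So the increases during this stage total at most $\sigma u$. Over all stages, they total at most
$$\frac{\tau_g}4\sum_{\sigma<b_a}\sqrt{\sigma b_a}\le\frac{\tau_gb_a}{4(1-2^{-1/2})}<\tau_gb_a.$$
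Hence $U_a(x)\le(1+\tau_g)b_a\le2b_a$ at all times.

*Each $R_\sigma$ is small.* Consider the end of stage $\sigma$. Let $s=|R|$, and suppose $s\ge k$. A size $a$ that occurs in $R$ satisfies $\sigma\le U_a(x)\le2b_a$. So every protected size of group $g$ that occurs in $R$ belongs to $W_g$.

The $2^s$ subsets of $R$ have different signatures. The vector $(M_h(S))_h$ has at most $\binom{s+k}k$ possible values. Each entry $N_g(S)$, and each entry $U_a(S)$ with $a\in A_g$, lies in $\{0,\dots,u_g\}$. Therefore
$$2^s\le\binom{s+k}k\prod_g(u_g+1)^{|W_g|+1}.$$
We have $\log\binom{s+k}k\le k\log(2es/k)=O(k^{7/8}s^{1/8})$. Also $u_g+1\le z_g$, and Lemma 8 applies by (6). Taking logarithms gives $s=O(k^{7/8}s^{1/8})$, and so $s=O(k)$. $\blacksquare$

## 6. The dynamic program

**Lemma 10.** *Suppose a $0$-solution exists. In time $2^{O(k)}\log(2m)$ one can compute a $2$-solution whose cost is at most the cost of every $0$-solution.*

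**Proof.** We build a solution from the highest binary digit to the lowest, by a shortest-path computation.

*States.* For a multiset $y$ of configurations, define the residual demands
$$\mu_h=m_h-M_h(y),\qquad r_g=n_g-N_g(y).$$
Call $a\in A_g$ *live* for $y$ if $r_g>\tau_gb_a$. The *state* of $y$ lists all $\mu_h$, all $r_g$, and $U_a(y)$ for the live sizes $a$ only.

A *$\sigma$-step* adds $\sigma$ copies of one configuration to $y$, giving $y'$. It is *legal* if all residual demands remain nonnegative and
$$U_a(y')\le(1+\tau_g)b_a\qquad\text{for every }g\text{ and every }a\in A_g\text{ that is live for }y.$$
Adding configurations can only shrink the set of live sizes. So the state of $y$ and the step determine both legality and the state of $y'$.

*The graph.* Its nodes are pairs $(\sigma,\text{state})$, with $\sigma\le m$, that satisfy
$$\sum_h\mu_h\le2Ck\sigma,\qquad\sum_gg\,r_g\le4Ck^2\sigma.\tag{8}$$
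There are two kinds of arcs between nodes.

- A legal $\sigma$-step keeps $\sigma$ and updates the state. Its cost is the total cost of the added configurations.
- For $\sigma>1$, an arc of cost $0$ replaces $\sigma$ by $\sigma/2$ and keeps the state.

The source has the largest $\sigma\le m$ and the state of the empty multiset. The sink has $\sigma=1$ and all residual demands zero; no size is live there. The graph is acyclic. We generate the part reachable from the source, and return the multiset built along a cheapest source–sink path.

*A cheap path exists.* Let $x^*$ be a $0$-solution, and take $x=\sum_\sigma\sigma R_\sigma$ from Theorem 9. For decreasing $\sigma$, make one $\sigma$-step for each element of $R_\sigma$. Every partial multiset $y$ is contained in the $1$-solution $x$, so all steps are legal.

While we are at scale $\sigma$, the multiset $x-y$ is contained in $\sum_{\sigma'\le\sigma}\sigma'R_{\sigma'}$. It thus has at most $2Ck\sigma$ elements, and (8) follows from (6). We obtain a source–sink path of cost $\mathrm{cost}(x)\le\mathrm{cost}(x^*)$.

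*Every source–sink path gives a $2$-solution.* The colour counts and group counts are exact at the sink. Fix $a\in A_g$, and consider the first moment at which $a$ is not live. Then $U_a\le(1+\tau_g)b_a$, because either no step has been made or $a$ was live before the last step. From then on, exactly $r_g\le\tau_gb_a$ slots of group $g$ are added. So at the end $U_a\le(1+2\tau_g)b_a$.

*Each scale has $2^{O(k)}$ reachable nodes.* Let $y$ be built along a path to a node of scale $\sigma$. All multiplicities in $y$ are divisible by $\sigma$. Hence the residues of $\mu_h$ and $r_g$ modulo $\sigma$ are fixed, and these numbers are determined by $\lfloor\mu_h/\sigma\rfloor$ and $u_g:=\lfloor r_g/\sigma\rfloor$.

By (8), the $k$ numbers $\lfloor\mu_h/\sigma\rfloor$ have sum at most $2Ck$, which leaves $2^{O(k)}$ choices. Also $\sum_ggu_g\le4Ck^2$, which leaves $2^{O(k)}$ choices of $u$ by Lemma 4.

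Fix these choices. They determine which sizes are live. Define $z_g$ and $W_g$ by (7). If $a\in A_g$ is live and $U_a(y)\ne0$, then
$$\sigma\le U_a(y)\le2b_a<\frac{2r_g}{\tau_g}<\frac{\sigma z_g}2.$$
The second inequality holds because $a$ was live at all earlier steps, and those steps were legal. Thus a live size outside $W_g$ has $U_a(y)=0$. For a live size in $W_g$, the integer $U_a(y)/\sigma$ has at most $z_g$ possible values. The rest of the state therefore has at most
$$\prod_gz_g^{|W_g|}=2^{O(k)}$$
possible values, by Lemma 8 with $s=2Ck$.

There are at most $\log(2m)$ scales, and each node has $2^{O(k)}$ outgoing arcs. Storing the nodes of each scale in a balanced search tree gives the claimed running time. $\blacksquare$

## 7. Constructing the schedule

**Lemma 11.** *Given a $2$-solution $x$, one can compute the following in time $2^{O(k)}+O(n+m)$:*

- *a colour-preserving bijection between the elements of $x$ and the machines;*
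- *a schedule of $I$ in which each machine has the group counts of its configuration, and a load within $8k$ of the load of its configuration.*

**Proof.** *Existence with error $7k$.* Match configurations to machines of the same colour in any way. We first assign the jobs of $I$ fractionally to the slots.

Fix a group $g$ and put $\theta=1/(1+2\tau_g)$. Give each slot of size $a\in A_g$ a fraction $\theta/b_a$ of every job of class $a$. Each such job is used to the extent $\theta U_a(x)/b_a\le1$. The group has $n_g$ jobs and $n_g$ slots, so the unused job fractions total $(1-\theta)n_g$. Divide them equally among the slots of the group. Every job is now fully assigned, and every slot holds a total of one job.

By (5), the size placed in a slot of size $a\in A_g$ differs from $a$ by at most
$$1+(1-\theta)k\le1+2g\le3g.$$
By (3), each machine's fractional load is within $6k$ of the load of its configuration. Lemma 5 with $w=k$ gives an integral schedule with the same group counts and error at most $7k$.

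*Computation.* Applying Lemma 5 to all jobs would take polynomial time. To obtain linear time, we apply it to only $2^{O(k)}$ jobs.

For each configuration $c$, let $x_c$ be its multiplicity in $x$. Let $Z_c$ be the family of multisets of integers from $\{k,\dots,k^2\}$ that have the group counts of $c$ and a sum within $7k$ of the load of $c$. By Lemma 4, $|Z_c|\le2^{O(k)}$. Regard multisets as multiplicity vectors, and let $\zeta^I$ be the vector of size multiplicities of $I$. Consider the linear system
$$\sum_{\zeta\in Z_c}\xi_{c,\zeta}=x_c\quad\text{for all }c,\qquad\sum_c\sum_{\zeta\in Z_c}\xi_{c,\zeta}\,\zeta=\zeta^I,\qquad\xi\ge0.$$

The schedule from the first part shows that this system is feasible. It has $2^{O(k)}$ variables and constraints. Linear programming finds a rational solution in time $2^{O(k)}\log^{O(1)}(n+m)$. By the inequality $XY\le X^2+Y^2$, this is at most $2^{O(k)}+O(n+m)$.

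For each pair $(c,\zeta)$, fill $\lfloor\xi_{c,\zeta}\rfloor$ machines of configuration $c$ according to $\zeta$. Using one list of jobs per size, this takes time $2^{O(k)}+O(n+m)$.

Let $\eta_{c,\zeta}$ be the fractional part of $\xi_{c,\zeta}$. Exactly $t_c=\sum_\zeta\eta_{c,\zeta}$ machines of configuration $c$ remain. If $t_c>0$, give each of them the fractional multiset $t_c^{-1}\sum_\zeta\eta_{c,\zeta}\,\zeta$. This assigns exactly the remaining jobs fractionally, with the correct group counts and with load error at most $7k$.

Only $2^{O(k)}$ machines and jobs remain. Lemma 5 rounds their assignment in time $2^{O(k)}$ and adds at most $k$ to the error. $\blacksquare$

**Proof of Theorem 3.** Construct $I$ and the multiplicities $b_a$ as in Section 4. By Lemma 7, every short schedule $\ell^*$ gives a $0$-solution whose load vector $\lambda^*$ satisfies $\|\lambda^*-\ell^*\|_\infty\le9k$. In particular, a $0$-solution exists.

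If $\Phi$ is a sum, apply Lemma 10 once. If $\Phi$ is a maximum, use each of the $O(k^3)$ table entries as a threshold. Replace the entries above the threshold by $1$ and the others by $0$, and apply Lemma 10. Keep the result for the smallest threshold at which the returned cost is $0$. In both cases we obtain a $2$-solution $x$ whose $\Phi$-value is at most that of every $0$-solution.

Apply Lemma 11 to $x$, and let $\lambda_i$ be the load of the configuration of machine $i$. Property 2 holds by the choice of $x$.

Finally, restore the original sizes and unpack the bundles. By (3), each machine has at most $2k$ jobs of $I$, so its load grows by at most $2k$. Put the remainder set aside in Section 4.1 on any one machine, which adds less than $k$. Hence
$$|\ell_i-\lambda_i|\le8k+2k+k=11k,$$
which is property 1.

The total running time is $O(n+m)+2^{O(k)}\log^{O(1)}(n+m)=2^{O(k)}+O(n+m)$. $\blacksquare$

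## 8. Open questions

The lower bound of [4, 11] does not exclude a dependence of $2^{o(1/\varepsilon)}$ for $P||C_{\max}$, and we do not know whether one is possible. It also remains open whether $2^{O(1/\varepsilon)}$ can be achieved on uniform machines with unrestricted speeds.
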